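\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{fact}{Fact}
\newtheorem{example}{Example}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Peski}{P\k{e}ski}

\begin{document}

\title{Bargaining with mechanisms under two-sided private information:
uniqueness in the gap case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two privately informed players bargain over a good and transfers. In each
period a randomly chosen player may offer any mechanism. We allow arbitrary
finite type distributions on both sides, provided that there is a gap between
their supports. An equilibrium exists for every discount factor. For generic
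priors, as the players become patient, delay vanishes and the payoffs of all
perfect Bayesian equilibria converge to a single interim efficient profile.
The limit is implemented by a buy-or-sell offer followed by resale. No
refinement is used. With private information on both sides, uniqueness was
previously known for two types per player.
\end{abstract}

\section{Introduction}

When the parties know each other's preferences, bargaining theory makes a sharp
prediction: they agree at once on a unique division (Rubinstein, 1982). Private
information usually destroys this prediction. An offer by an informed player is
also a signal, and the freedom to interpret unexpected offers supports many
equilibria. The literature typically restores a prediction by letting only an
uninformed player make offers (Fudenberg, Levine and Tirole, 1985; Gul,
Sonnenschein and Wilson, 1986), or by restricting beliefs and strategies (see
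the survey by Ausubel, Cramton and Deneckere, 2002).

\Peski{} (2022) takes another route. He lets the players offer arbitrary
mechanisms instead of prices, and shows that with one good, transfers and
one-sided private information the equilibrium outcome is unique. \Peski{}
(2024) considers a random-proposer game with private information on both sides.
He shows that ex ante payoffs are unique when each player has two types.

These results leave open what happens when both players are informed and have
more than two types. It is not clear what the outcome should be, or whether
there is only one. With many types, a rejection can reveal information in many
ways, and a proposer has to be protected against all of them.

We answer the question in the gap case, in which it is common knowledge that
player 2 values the good more than player 1 does. Apart from this, the two
finite type distributions are arbitrary. The solution concept is perfect
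Bayesian equilibrium, without stationarity or any refinement. Let $\beta$ be
the probability that player 1 proposes. Call his \emph{resale value} the payoff
that he would get by owning the good and posting a monopoly price. We show that
the patient limit of every equilibrium has the following description. Player 1
holds a share $\beta$ of the good. He either buys the other share and resells
the good, or sells his own share. Both trades use the same unit price, and this
price is the quantile of his resale value at which he buys with probability
$\beta$.

The result has three implications. First, offers of mechanisms give a generically
unique prediction, without delay, for any number of types on both sides. To our
knowledge this is the first such result. Second, the outcome is interim
efficient, but it need not be ex post efficient, even though everybody knows
who should get the good. Third, the outcome favors the player with the lower
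values. Compared with a lottery in which the winner dictates the terms, each of
his types is weakly better off and each type of his opponent is weakly worse
off.

The main difficulty is that the usual argument by extremal payoffs (Shaked and
Sutton, 1984) does not close. A deviation by player 1 changes the belief about
him, and a rejection by player 2 changes the belief about her. At some of these
beliefs, his offer falls short by an amount comparable to the cost of one period
of delay. Repeated in every period, such a shortfall could add up to a positive
rent. We therefore study a one-parameter family of payoff guarantees. The
largest violation of a guarantee is a convex function of the parameter. We show
that a positive rent would give this function a kink at every point of an
interval, which is impossible.

The paper proceeds as follows. After a review of related work, Section
\ref{model} sets out the game. Section \ref{equilibrium} constructs an
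equilibrium, and Section \ref{limit} characterizes the limits of all equilibria.
Section \ref{discussion} compares the outcome with random dictatorship and
states what remains open. Section \ref{conclusion} closes the main text, and the
appendices contain the proofs.

\subsection*{Related literature}

The closest work is \Peski{} (2022, 2024). We owe to these papers the game, the
benchmark of random monopoly, and the method of bounding payoffs by offers that
cannot be refused. The idea that a player can capture the surplus above the
benchmark by revealing information before an offer also comes from his analysis
of two types. Our Lemma \ref{elicit} adapts the belief elicitation mechanism of
\Peski{} (2026, Theorem 0) to two informed players. Since details of the
formulations differ, we prove everything that we use. The main new step is
Lemma \ref{one}.

Inderst (2003) studies offers of menus with one-sided private information. Okada
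(2016) and de Clippel, Fanning and Rozen (2022) allow private information on
both sides but assume that types become verifiable. Myerson (1984) gives an
axiomatic solution for unverifiable types. Each proposer in our game is an
informed principal in the sense of Myerson (1983). We deter deviations by
choosing beliefs through a fixed point, as in Maskin and Tirole (1990); see also
Mylovanov and Tr\"oger (2014).

Buy-or-sell offers are familiar from the dissolution of partnerships (Cramton,
Gibbons and Klemperer, 1987; McAfee, 1992). Lu, Lu and Riis (2021) show that an
informed bidder can obtain sure acceptance by pairing a bribe for his opponent's
withdrawal with a request for his own. Our offers use this two-option device. In
their model a rejection leads to an auction, whereas here it leads to more
bargaining.

\section{The model}\label{model}

Player 1 (he) has value $s\in S$ for a good and player 2 (she) has value $t\in
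T$. The sets $S$ and $T$ are finite, and their extreme points satisfy
\[
0<\underline s\le\bar s<\underline t\le\bar t .
\]
Values are private and independent. We write $\nu$ for a distribution on $S$ and
$\mu$ for a distribution on $T$, and we put $I=[\underline s,\bar s]$. An
allocation gives the good to player $i$ with probability $q_i\ge0$ and charges
this player $\tau_i$, where $q_1+q_2\le1$ and $\tau_1+\tau_2\ge0$. Thus money may be
burned. We require $|\tau_i|\le\bar\tau$ for a fixed $\bar\tau\ge20\bar t$. A
player with value $v$ gets $\delta^{n-1}(vq_i-\tau_i)$ from an agreement in
period $n$, where $\delta\in(0,1)$. Perpetual disagreement gives zero.

A \emph{mechanism} consists of a finite action set for each player and a map
from action pairs to allocations. Each period has three stages.
\begin{enumerate}
\item Both players send public, costless messages from a finite set with at
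least $|S|$ elements.
\item Player 1 becomes the proposer with probability $\beta\in(0,1)$, and player
2 otherwise. The proposer offers a mechanism.
\item If the responder accepts, the mechanism is played and the game ends.
Otherwise the next period begins.
\end{enumerate}
A public random signal, uniform on $[0,1]$, is drawn before each move.

An \emph{equilibrium} consists of measurable behavior strategies and a common
belief $(\nu,\mu)$ at every public history. The belief about a player changes
only when that player moves. It is then a conditional distribution derived from
the previous belief and the player's strategy, so it is unrestricted after an
unexpected move. Every type acts optimally at every history, including types
that currently have probability zero.

Let $u=(u_1,u_2)$ list the expected payoffs of all types. Let $\E(\delta)$ be
the closure of the set of triples $(\nu,\mu,u)$ such that $u$ is an equilibrium
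payoff of the game that starts with beliefs $(\nu,\mu)$. Payoffs in $\E(\delta)$
are nonnegative, since a player can reject everything and offer only the null
allocation. A triple is \emph{feasible} if $u$ is generated by a direct
mechanism that is incentive compatible for all types at $(\nu,\mu)$. The
feasible triples form a compact set. This set contains $\E(\delta)$, because
discounted equilibrium allocations define such a mechanism. In a feasible triple
each $u_i$ is convex and nondecreasing. We extend $u_1$ to $I$ by linear
interpolation.

\section{A buy-or-sell equilibrium}\label{equilibrium}

Suppose that player 1 owns the good and posts a price $p\in T$. His payoff and
his resale value are
\[
R_p(s)=s+(p-s)\mu(t\ge p),\qquad m(s)=\max_{p\in T}R_p(s),\qquad s\in I .
\]
Both depend on $\mu$. A maximizer is called an \emph{optimal price} for $s$. The
following properties are immediate from the formula for $R_p$.

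\begin{fact}\label{prices}
The function $m$ is nondecreasing and at least $\underline t$. Every optimal
price lies in $\supp\mu$. For $p<p'$, the difference $R_{p'}(s)-R_p(s)$ is affine
in $s$ with slope $\mu(p\le t<p')$, and it is at most $(p'-p)\mu(t\ge p')$.
\end{fact}

For $a\in(0,1)$, a point $z\in I$ is an \emph{$a$-cutoff} of $\nu$ if
$\nu(s>z)\le a\le\nu(s\ge z)$. Let $\nu^a$ be the measure of mass $a$ that
agrees with $\nu$ above $z$ and vanishes below $z$. It does not depend on the
choice of cutoff, and it is continuous in $\nu$.

The \emph{buy-or-sell mechanism} with share $a$ is defined by beliefs
$(\nu,\mu)$, an $a$-cutoff $z$, and an optimal price $p(s)$ for each type,
possibly random. Put $c=m(z)$. Both players report their types. If $s<z$, player
2 gets the good and pays $ac$ to player 1. If $s>z$, player 1 pays $(1-a)c$ to
player 2 and gets the good, which he resells to her at $p(s)$ if $t\ge p(s)$.
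Type $z$ is randomized between the two options so that player 1 buys with total
probability $a$. Truthful reporting is dominant for player 2 and optimal for
player 1. The payments $ac$ and $(1-a)c$ cancel in expectation, so the payoffs
are
\begin{equation}\label{B}
B_1(s)=ac+(m(s)-c)^+,\qquad
B_2(t)=(1-a)t+\sum_s\nu^a(s)\,(t-p(s))^+ .
\end{equation}
When prices are random, the last expression is an expectation.

Our first lemma bounds what any mechanism can achieve. Its second part implies
that no mechanism gives player 2 at least $(1-a)t$ and player 1 more than $B_1$
on average.

\begin{lemma}\label{weights}
Let $(\nu,\mu,u)$ be feasible, and let $Q(s)$ be the probability that type $s$
gets the good in a mechanism that generates it. Suppose that $z\in I$,
$p\in\supp\mu$ and $\kappa\in[0,1]$ satisfy $R_p(z)-R_{p'}(z)\ge\kappa(p-p')$ for
all $p'<p$ in $\supp\mu$. Put
\[
m_\kappa(s)=\max_{p'\in T,\;p'\ge p}\{R_{p'}(s)-\kappa(p'-p)\mu(t\ge p')\}.
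\]
Then there is a distribution $\omega$ on $\supp\mu$ with
$\sum_t\omega(t)\min\{t,p\}=R_p(z)$ such that, for any choice of points
$s'\in[z,\bar s]$, one for each $s\in S$,
\begin{equation}\label{W1}
\sum_t\omega(t)\big[u_2(t)-(t-p)^+\big]\le
\sum_s\nu(s)\big[m_\kappa(s')+Q(s)(s-s')-u_1(s)\big].
\end{equation}
In particular, for every $z\in I$ there is a distribution $\omega$ on $\supp\mu$
whose mean is $m(z)$, whose largest support point is the lowest optimal price for
$z$, and for which
\begin{equation}\label{W2}
\omega\cdot u_2+\nu\cdot u_1\le
\sum_s\nu(s)\big[m(\max\{s,z\})-Q(s)(z-s)^+\big].
\end{equation}
\end{lemma}
\begin{proof} Given in Appendix \ref{pf-weights}. \end{proof}

Let $r=1-\delta(1-\beta)$, which lies in $(\beta,1)$. This is the share that
player 1 would keep as a proposer under complete information.

\begin{proposition}\label{exist}
Fix $\delta$, beliefs $(\nu,\mu)$, and a buy-or-sell mechanism with share $r$ and
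payoffs $B$. There is an equilibrium with agreement in the first period and
payoffs
\begin{equation}\label{Y}
u_1(s)=\frac\beta r\,B_1(s),\qquad
u_2(t)=\frac\beta r\,B_2(t)+\Big(1-\frac\beta r\Big)t .
\end{equation}
\end{proposition}
\begin{proof} Given in Appendix \ref{pf-exist}. \end{proof}

In this equilibrium player 1 talks before anybody proposes. Each buying type
announces his value, and the selling types imitate these announcements at
random. After every announcement, the highest remaining type has probability at
least $r$. At such a belief player 2 has nothing to gain from screening.

\section{The limit of all equilibria}\label{limit}

We now bound the payoffs of both players from below. A proposer cannot control
how a deviation is interpreted. The next lemma lets the proposer make the terms
of the offer depend on that interpretation.

\begin{lemma}\label{elicit}
For each belief $\pi$ about the proposer, let $\M_\pi$ be a direct mechanism with
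transfers at most $3\bar t$ in absolute value. Suppose that truthful reporting in
$\M_\pi$ is dominant for the proposer, and is optimal for the responder under
$\pi$. Suppose also that the resulting payoff $V(v,\pi)$ of each responder type
$v$ is continuous in $\pi$. Then for each $\iota>0$ there is a mechanism with the
following properties, in every Bayesian equilibrium, for every $\pi$ and every
belief about the responder.
\begin{enumerate}
\item[(i)] Each type $v$ of the responder gets at least $V(v,\pi)-\iota$.
\item[(ii)] Each type of the proposer gets at least the payoff from truthful play
of a lottery over the mechanisms $\M_{\pi'}$, minus $\iota$. The lottery depends
only on $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof} Given in Appendix \ref{pf-elicit}. \end{proof}

Player 2 can secure her complete information payoff by a buy-or-sell offer.

\begin{lemma}\label{two}
For every $\delta$, every triple in $\E(\delta)$ satisfies $u_2(t)\ge(1-\beta)t$
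for all $t\in T$.
\end{lemma}
\begin{proof} Given in Appendix \ref{pf-two}. \end{proof}

The guarantee of player 1 concerns pairs of types rather than single types.
Together, his lowest type and any type $h$ get as much as if they could pass
his whole share to $h$.

\begin{lemma}\label{one}
For every $\varepsilon>0$ and all $\delta$ close enough to one, every triple in
$\E(\delta)$ satisfies
\[
(1-\beta)u_1(\underline s)+\beta u_1(h)\ge\beta m(h)-\varepsilon
\qquad\text{for all }h\in S .
\]
\end{lemma}
\begin{proof} Given in Appendix \ref{pf-one}. \end{proof}

The two guarantees exhaust the available surplus. This gives our main result.

\begin{proposition}\label{main}
Fix priors $(\nu,\mu)$ with full support. Take any sequence of equilibria with
$\delta\to1$ whose payoffs converge to $u$.
\begin{enumerate}
\item[(i)] There is a $\beta$-cutoff $z$ of $\nu$ such that
\[
u_1(s)=\beta m(z)+\big(m(s)-m(z)\big)^+\qquad\text{for all }s\in S.
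\]
The ex ante payoff of player 1 is $\sum_s\nu^\beta(s)m(s)$.
\item[(ii)] The expected discount factor at the time of agreement converges to
one, and the expected amount of burned money converges to zero.
\item[(iii)] If each $s\in\supp\nu^\beta$ has a unique optimal price $p(s)$, then
\[
u_2(t)=(1-\beta)t+\sum_s\nu^\beta(s)\,(t-p(s))^+\qquad\text{for all }t\in T,
\]
and no other feasible profile gives every type at least $u$.
\end{enumerate}
\end{proposition}
\begin{proof} Given in Appendix \ref{pf-main}. \end{proof}

The cutoff and the optimal prices are unique for all priors outside finitely many
hyperplanes. For these priors, the set of equilibrium payoffs is nonempty and
shrinks to a single point as $\delta\to1$. That point is the payoff of the
buy-or-sell mechanism with share $\beta$. Proposition \ref{main} also applies if
talk or public signals are removed, since any equilibrium without them extends to
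one in which they are ignored.

\begin{example}
Let $s$ be uniform on $\{3,6,9\}$, let $t$ be uniform on $\{12,21,30\}$, and let
$\beta=1/2$. The optimal price is $21$ for every $s$, and the resale values are
$15$, $16$ and $17$. The cutoff is $6$, so each half of the good trades at $8$.
The payoffs of all equilibria converge to $u_1=(8,8,9)$ and $u_2=(6,10.5,19.5)$.
\end{example}

Two features of the example are worth noting. First, type $12$ of player 2 ends
up without the good half of the time. Offers of mechanisms remove delay, but they
do not remove monopoly pricing. Second, type $3$ of player 1 gets more than half
of his resale value. He sells his share at a price set by a type who makes better
use of it.

\section{Discussion}\label{discussion}

\subsection{Random dictatorship}

Suppose instead that player 1 gets the good with probability $\beta$ and then
posts an optimal price, while player 2 gets it otherwise. The payoffs are $\beta
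m(s)$ and $(1-\beta)t+\beta\sum_s\nu(s)(t-p(s))^+$. If either player has only one
type, these agree with Proposition \ref{main}. In general they do not. With
$c=m(z)$,
\[
u_1(s)-\beta m(s)=(1-\beta)(m(s)-c)^++\beta(c-m(s))^+\ge0 .
\]
Optimal prices rise with $s$ by Fact \ref{prices}, and $\nu^\beta/\beta$
stochastically dominates $\nu$. Under the hypothesis of part (iii), each type of
player 2 therefore gets at most her payoff from random dictatorship. Bargaining
moves the right to resell to the types who value it most, and the gain goes to
player 1.

\subsection{Overlapping supports}

Our proof uses the gap in an essential way. The monopoly payoff of player 2 is
then $t$, whatever she believes about player 1, and every resale price exceeds
every value of player 1. Both properties fail when the supports overlap. We do
not know whether uniqueness holds for overlapping supports with many types, and
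our result does not contain the binary cases with interleaved values. Continuous
type distributions, and uniqueness at a fixed discount factor, are also outside
the result.

\section{Conclusion}\label{conclusion}

We have solved the patient limit of bargaining with mechanisms for arbitrary
finite type distributions with a gap. Although both players signal through their
offers and their rejections, all equilibria generically lead to the same payoffs.
The players act as if they owned the good in proportion to their proposal
probabilities and dissolved this partnership by a buy-or-sell offer, at a price
determined by the resale value of the player with the lower values.

\appendix
\section*{Appendix}

Throughout the proofs we choose units so that $\bar t=1$, and we write
$\gamma=\underline t-\bar s>0$. We use $Q(s)$ and $Q_2(t)$ for the interim
probabilities that players 1 and 2 get the good.

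\section{Proof of Lemma \ref{weights}}\label{pf-weights}

Write $\supp\mu=\{t_1<\dots<t_n\}$ and $p=t_j$. Let $f$ be the largest convex
function on $[t_1,p]$ with $f(t_k)\le R_p(z)-R_{t_k}(z)$ for all $k\le j$. Then
$f(t_1)=R_p(z)-t_1$, $f(p)=0$ and $f(t)\ge\kappa(p-t)$.

Define $\omega$ by its tails. For $k<j$, let $\omega(t>t_k)$ be minus the slope
of $f$ on $[t_k,t_{k+1}]$. For $k\ge j$, let $\omega(t>t_k)=\kappa\mu(t>t_k)$.
These numbers are nonnegative and nonincreasing in $k$. Each linear piece of $f$
joins two of the bounding points, say at $t_l<t_{l'}$. By Fact \ref{prices},
minus its slope is at most $\mu(t\ge t_{l'})$. Hence $\omega$ is a distribution,
and $\omega(t>t_k)\le\mu(t>t_k)$ for all $k$.

Let $J(x)=\sum_t\omega(t)(t-x)^+$. For $k\le j$ we have $J(t_k)-J(p)=f(t_k)$. In
particular, $\sum_t\omega(t)\min\{t,p\}=t_1+f(t_1)=R_p(z)$. For $k>j$ we have
$J(t_k)-J(p)\le-\kappa(t_k-p)\mu(t\ge t_k)$. Together with Fact \ref{prices},
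this gives
\begin{equation}\label{A1}
R_{t_k}(s')+J(t_k)\le m_\kappa(s')+J(p)\qquad\text{for all $k$ and all }s'\in[z,\bar s].
\end{equation}

We now iron, as in Myerson (1981). Let $\Gamma$ be the smallest concave function
on $[0,1]$ with $\Gamma(0)=0$ and $\Gamma(\mu(t\ge t_k))\ge t_k\mu(t\ge
t_k)+J(t_k)$ for all $k$. Put $w_k=\Gamma(\mu(t\ge t_k))-\Gamma(\mu(t>t_k))$. By
concavity, \eqref{A1}, and $s'\le m_\kappa(s')$,
\[
\sum_k\big(w_k-s'\mu(t_k)\big)^+=\max_y\{\Gamma(y)-s'y\}\le m_\kappa(s')+J(p)-s'.
\]
The budget constraint and the incentive constraints $u_2(t_{k+1})-u_2(t_k)\ge
Q_2(t_k)(t_{k+1}-t_k)$ give the first inequality in
\begin{align}
\omega\cdot u_2&+\nu\cdot u_1-\sum_s\nu(s)sQ(s)\notag\\
&\le\sum_k\Big[\mu(t_k)t_k-\big(\mu(t>t_k)-\omega(t>t_k)\big)(t_{k+1}-t_k)\Big]Q_2(t_k)
\le\sum_kw_kQ_2(t_k).\label{A2}
\end{align}
Here the term involving $t_{n+1}$ is zero. The second inequality holds because
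$Q_2$ is nonnegative and nondecreasing, and the brackets with index at least $k$
sum to $t_k\mu(t\ge t_k)+J(t_k)\le\sum_{l\ge k}w_l$. Finally, for each $s$,
\begin{equation}\label{A3}
\sum_kw_kq_2(s,t_k)\le\sum_k\big(w_k-s'\mu(t_k)\big)^++s'(1-Q(s))
\le m_\kappa(s')+J(p)-s'Q(s).
\end{equation}
Averaging \eqref{A3} under $\nu$ and using \eqref{A2} proves \eqref{W1}.

For \eqref{W2}, let $p$ be the lowest optimal price for $z$, and take $\kappa=0$
and $s'=\max\{s,z\}$. Then $\omega(t>p)=0$. Also $\omega(p)>0$: either $p=t_1$, or
all lower prices are strictly worse and the last slope of $f$ is negative. \qed

\section{Proof of Proposition \ref{exist}}\label{pf-exist}

Let $Y(\nu,\mu)$ be the convex hull of the profiles \eqref{Y}, over all
$r$-cutoffs and all lotteries over optimal prices. The correspondence $Y$ has a
closed graph and nonempty, compact, convex values consisting of feasible
profiles. We construct strategies that deliver each $y\in Y(\nu,\mu)$, using
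continuation payoffs from $Y$. Since payoffs are bounded and discounted, it is
enough to rule out one-shot deviations.

\medskip\noindent\emph{Prescribed play.}
The public signal selects one of the profiles \eqref{Y}, that is, a cutoff $z$
and prices. Player 2 sends a fixed message, and her messages never affect
beliefs. Player 1 sends each message $h\in\supp\nu^r$ with total probability
$\nu^r(h)/r$, in such a way that the posterior is
\[
\nu_h=r\mathbf 1_h+(\nu-\nu^r),
\]
where $\mathbf 1_h$ is the point mass at $h$. These posteriors average to $\nu$,
so such a strategy exists. Any other message is treated as one of these. The
point $z$ is an $r$-cutoff of $\nu_h$, and $h$ is the highest type in
$\supp\nu_h$. Let $B^h$ be the buy-or-sell mechanism for $(\nu_h,\mu)$ with the
same cutoff and prices. Its payoffs are $B_1^h=B_1$ and
$B_2^h(t)=(1-r)t+r(t-p(h))^+$.

If player 1 proposes, he offers $B^h$. If player 2 proposes, she offers the
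mechanism that runs $B^h$ with probability $\rho=\delta\beta/r$ and gives her the
good otherwise. These offers are accepted and played truthfully. After a
rejection, beliefs are unchanged and the same play is prescribed again. Since
$\beta+(1-\beta)\rho=\beta/r$, the payoffs after $h$ are given by \eqref{Y} with
$B^h$ in place of $B$. They average to \eqref{Y}, and every type of player 1 is
indifferent among messages. He is also indifferent about accepting, since
$\rho B_1=\delta(\beta/r)B_1$. Player 2 is willing to accept, since
$B_2^h(t)\ge\delta(1-\beta)t+\delta\beta(t-p(h))^+$.

\medskip\noindent\emph{Play after another offer.}
Fix any mechanism, and let $\pi$ be the belief about the proposer after it is
offered. Consider tuples consisting of
\begin{itemize}
\item an acceptance probability for each type of the responder;
\item a mixed action in the mechanism for each type of each player;
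\item posteriors about the responder after acceptance and after rejection;
\item a continuation payoff profile after rejection.
\end{itemize}
Map each tuple to the set of best replies, of posteriors consistent with Bayes'
rule, and of profiles in $Y$ at the beliefs after rejection. This correspondence
has a closed graph and nonempty convex values. By Kakutani's theorem it has a
fixed point, which describes optimal play after the offer.

Let $Z(\pi)$ be the convex hull of the payoff profiles at these fixed points. Each
of its elements can be attained using the public signal, and each is feasible.
The correspondence $Z$ is bounded and has a closed graph. We use the following
observation. Suppose that $H$ is an affine map from payoff profiles to vectors
indexed by the proposer's types, and that $\pi\cdot H(y)\le0$ for all $\pi$ and
all $y\in Z(\pi)$. Then $H(y)\le0$ for some $\pi$ and some $y\in Z(\pi)$. To see
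this, apply Kakutani's theorem to
$(\pi,y)\mapsto\arg\max_{\pi'}\pi'\cdot H(y)\times Z(\pi)$.

\medskip\noindent\emph{Deviations by player 1.}
Player 2 can reject, so every $y\in Z(\pi)$ has $y_2(t)\ge\delta(1-\beta)t=(1-r)t$.
Then \eqref{W2} at $z$ gives $\pi\cdot y_1\le\pi\cdot B_1$. The observation, with
$H(y)=y_1-B_1$, provides a belief and a continuation at which no type gains.

\medskip\noindent\emph{Deviations by player 2.}
Her prescribed offer gives her at least $(1-\rho r)t=(1-\delta\beta)t$. Take
$y\in Z(\pi)$ and put $G(t)=y_2(t)-(1-\delta\beta)t$. Compute $m$ and $R$ under
$\pi$. Player 1 can reject, so $y_1$ dominates an average of functions
$\rho[rc+(m(s)-c)^+]$ with various values of $c$. As $\nu_h(h)\ge r$, we get
\[
\nu_h\cdot y_1\ge\delta\beta m(h)\ge\delta\beta R_{\bar t}(h).
\]
No type in $\supp\nu_h$ exceeds $h$, so feasibility gives
\[
\pi\cdot y_2+\nu_h\cdot y_1\le\sum_t\pi(t)\big[h+(t-h)Q_2(t)\big].
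\]
We have $Q_2(\bar t)\le1$. For $t<\bar t$, incentive compatibility gives
$Q_2(t)\le(y_2(\bar t)-y_2(t))/(\bar t-t)$. Substituting these bounds yields
$\pi\cdot H(y)\le0$, where
\[
H(y)(\bar t)=G(\bar t),\qquad
H(y)(t)=\frac{(\bar t-h)G(t)-(t-h)G(\bar t)}{\bar t-t}\quad\text{for }t<\bar t .
\]
The observation provides a belief and a continuation with $H(y)\le0$. This implies
$G\le0$, so no type gains.

For each size of the action sets, the admissible choices above have a closed graph
in the beliefs, the promised payoffs and the mechanism. They can therefore be
selected measurably. \qed

\section{Proof of Lemma \ref{elicit}}\label{pf-elicit}

Let $\mathcal L$ be the following direct mechanism. One player is chosen by a fair
coin. If that player reports $v$, she or he gets the good with probability $v$
and burns $v^2/2$. Any lie in $\mathcal L$ costs at least some $\ell>0$.

Fix a small $\alpha>0$. Take a finite continuous partition of unity
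$(\varphi_{\pi'})$ on the simplex of beliefs, with $\varphi_{\pi'}$ supported near
$\pi'$. Put
\[
\widehat\M_\pi=(1-\alpha)\sum_{\pi'}\varphi_{\pi'}(\pi)\M_{\pi'}+\alpha\mathcal L .
\]
This mechanism is continuous in $\pi$, and truthful reporting in it is strictly
dominant for the proposer. Let the partition be fine enough. Then, under $\pi$,
truthful reporting beats every lie of the responder by at least $\alpha\ell/2$, and
gives type $v$ at least $V(v,\pi)-O(\alpha)$.

Take a finite grid such that each belief is within Euclidean distance $d$ of a
grid point. In the mechanism that we offer, each player reports a type and a grid
point. Call the grid points $\pi_P$ for the proposer and $\pi_R$ for the
responder. The mechanism $\widehat\M_{\pi_P}$ is applied to the reported types. In
addition, the responder burns $\alpha\|\pi_R-\mathbf 1_v\|^2$, where $v$ is the
proposer's reported type, and the proposer burns $10$ if $\|\pi_P-\pi_R\|>2d$. All
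transfers are within the bound $\bar\tau$.

Consider any Bayesian equilibrium. The proposer's type report affects his payoff
only through $\widehat\M_{\pi_P}$, so it is truthful. The report $\pi_R$ affects the
responder's payoff only through the quadratic score, so it is a grid point nearest
to $\pi$. The proposer can thus avoid the fine by also naming a nearest grid point.
The fine exceeds the range of his other payoffs, so $\|\pi_P-\pi\|\le3d$. For small
$d$, the responder's payoff from any type report is then arbitrarily close to that
in $\widehat\M_\pi$, apart from the score. Hence her type report is truthful. Both
claims follow when $\alpha$ is small; for (ii), let the proposer name a fixed grid
point nearest to $\pi$. \qed

\section{Proof of Lemma \ref{two}}\label{pf-two}

Let $e$ be the maximum of $(1-\beta)t-u_2(t)$ over $\E(\delta)$ and $t\in T$, and
suppose that $e>0$. Consider a history at which player 2 proposes and the belief
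about player 1 is $\nu$. Fix a $\beta$-cutoff $z$ of $\nu$ and a small $\iota>0$.
For each belief $\mu'$ about her, define $\M_{\mu'}$ as follows. With probability
$\delta$ it runs a buy-or-sell mechanism with share $\beta$, cutoff $z$ and beliefs
$(\nu,\mu')$. Otherwise it gives her the good. In both cases she pays him $\delta
e+2\iota$.

Let her offer the mechanism of Lemma \ref{elicit}, and let $\mu'$ be the resulting
belief about her. With $c=m(z)$ computed under $\mu'$, acceptance gives type $s$ at
least
\[
\delta\big[\beta c+(m(s)-c)^++e\big]+\iota .
\]
A rejection leads to a triple $(\nu',\mu',u)\in\E(\delta)$. By \eqref{W2} and the
definition of $e$,
\[
\nu'\cdot u_1\le\sum_s\nu'(s)\big[\beta c+(m(s)-c)^++e\big].
\]
Some type in $\supp\nu'$ therefore strictly prefers to accept. By Bayes' rule,
rejection cannot have positive probability. So the offer is accepted, the belief
about player 1 remains $\nu$, and type $t$ gets at least $(1-\delta\beta)t-\delta
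e-3\iota$.

When player 1 proposes, she can reject and get at least $\delta[(1-\beta)t-e]$.
Averaging over the proposer and letting $\iota\to0$ gives
$u_2(t)\ge(1-\beta)t-\delta e$ in every equilibrium. Hence $e\le\delta e$, a
contradiction. \qed

\section{Proof of Lemma \ref{one}}\label{pf-one}

For a triple $(\nu,\mu,u)$ write $b=u_1(\underline s)$. For $\theta\in[\beta,1]$,
$h\in I$ and $p\in T$, put
\[
\Delta_\theta(h,p)=\beta R_p(h)-(1-\theta)b-\theta u_1(h).
\]
Suppose that the lemma fails. Then there is a sequence $\delta_n\to1$ along which
$\E(\delta_n)$ converges in the Hausdorff metric to a compact set $\E$ of feasible
triples, and
\[
\varepsilon:=\max_{\E,\,h,\,p}\Delta_\beta(h,p)>0 .
\]
From now on, $p$ is the \emph{lowest} price at which this maximum is attained.
Choose $\xi\in(0,1]$ such that $\Delta_\beta(h,p')\le\varepsilon-\xi$ on $\E$ for
all $h$ and all $p'<p$. Define
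\[
E(\theta)=\max_{\E,\,h}\Delta_\theta(h,p),\qquad
E_n(\theta)=\max_{\E(\delta_n),\,h}\Delta_\theta(h,p).
\]
Then $E$ is convex and continuous, $E(\beta)=\varepsilon$, and $E_n(\theta)\to
E(\theta)$. We will show that $E$ is not differentiable at any $\theta>\beta$ close
to $\beta$. This is impossible for a convex function.

\subsection*{Step 1: posted prices}

A \emph{posted price} is a pair $(x,A)$ with $x\in S$ and
$A\in\{\nu(s>x),\nu(s\ge x)\}$. Thus $A$ is the probability that player 1 buys at
price $x$, under one of the two ways to break ties.

Every feasible triple can be decomposed into posted prices. For $v\in[0,1]$, let
$x_v$ be the largest maximizer of $vx-u_1(x)$ over $x\in S$, and let
$A_v=\nu(Q(s)>v)$. Incentive compatibility gives $Q(s)>v$ for $s>x_v$ and
$Q(s)\le v$ for $s<x_v$. So $(x_v,A_v)$ is a posted price. Also
$u_1(s)=b+\int_0^1(s-x_v)^+dv$ on $I$. For a level $\sigma\in[0,1]$, put
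\[
\bar u(s)=b+\int_0^\sigma(s-x_v)^+dv,\qquad \bar Q(s)=\min\{Q(s),\sigma\}.
\]
The function $\bar u\le u_1$ is obtained by capping the slope of $u_1$ at $\sigma$.
For any $z\in I$ we have
$\bar u(s)+\bar Q(s)(z-s)=b+\int_0^\sigma(z-x_v)\mathbf 1\{Q(s)>v\}\,dv$. Hence
\begin{equation}\label{layers}
\sum_s\nu(s)\big[\bar u(s)+\bar Q(s)(z-s)\big]=b+\int_0^\sigma A_v(z-x_v)\,dv .
\end{equation}

Now fix $\nu$ and numbers $\beta\le r<\theta<1$, and put $\lambda=r/\theta$. For
$z\in I$ define, with maxima over posted prices,
\[
D_1(z)=\max\,(A-\theta)(x-z),\qquad D_2(z)=\max\,A(x-z).
\]
Both are nonnegative and continuous in $(\nu,\theta,z)$. We have $D_1(z)=0$ exactly
when $z$ is a $\theta$-cutoff, and $D_2(z)=0$ only if $\nu(s>z)=0$. Let
\begin{equation}\label{K}
K=\min_{z\in I}\frac{\lambda D_1(z)+(1-\lambda)D_2(z)}{p-z}.
\end{equation}
Let $z$ be a minimizer, and put $N=\nu(s>z)$. Evaluating \eqref{K} at a
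$\theta$-cutoff shows that
\begin{equation}\label{Ksmall}
0\le K\le(1-\lambda)/\gamma .
\end{equation}

Call two posted prices an \emph{active pair} if $(x_1,A_1)$ attains $D_1(z)$ and
$(x_2,A_2)$ attains $D_2(z)$. Put $X=\lambda A_1+(1-\lambda)A_2$. Every active pair
satisfies
\begin{equation}\label{cash}
\lambda(A_1-\theta)x_1+(1-\lambda)A_2x_2=K(p-z)+(X-r)z .
\end{equation}
We claim that some active pair has $X\le r+K$ and some active pair has $X\ge r+K$.
The function $\lambda D_1+(1-\lambda)D_2-K(p-\cdot)$ is a maximum of finitely many
affine functions and is minimized over $I$ at $z$. The affine function of an active
pair has slope $r+K-X$. This gives the first pair if $z<\bar s$, and the second if
$z>\underline s$. If $z=\bar s$, some active pair has $A_1\le\theta$ and $A_2=0$, so
$X\le r$. If $z=\underline s$, some active pair has $A_1\ge\theta$, and then
$x_1,x_2<p$ implies $K(p-z)\le(X-r)(p-z)$. The claim follows.

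For a pair with $X\le r+K$, equation \eqref{cash} gives
$(1-\lambda)A_2(p-x_2)\le\lambda(\theta-A_1)(p-x_1)$. If $D_2(z)>0$, this implies
$\theta-A_1\ge\gamma(1-\lambda)D_2(z)>0$. Since $D_1(z)\ge0$, we then have $x_1\le z$
and so $A_1\ge N$. If $D_2(z)=0$, then $N=0$. In both cases
\begin{equation}\label{C}
\theta-N\ge\gamma(1-\lambda)D_2(z).
\end{equation}

\subsection*{Step 2: an offer that must sometimes be rejected}

Fix $\theta\in(\beta,1)$ with $E(\theta)>0$. Take $n$ so large that
$r=1-\delta_n(1-\beta)<\theta$ and $e:=E_n(\theta)>0$. For each $\nu$, choose a
lottery over active pairs under which the mean of $X$ is $r+K$. The mean of
\eqref{cash} is then $Kp$.

Define a direct mechanism $\M_\nu$ as follows. Player 1 pays $e$ to player 2. If she
reports $t\ge p$, she gets the good and pays him $rp$. Otherwise an active pair is
drawn. With probability $\lambda$, she pays him $\theta x_1$ and he may buy the good
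at the posted price $(x_1,A_1)$. With probability $1-\lambda$, he may buy it at the
posted price $(x_2,A_2)$. His report determines whether he buys. If he does not, she
gets the good.

Truthful reporting is dominant for player 1. Under $\nu$, player 2 gets $t-rp+e$ from
a report of at least $p$, and $(1-r-K)t+Kp+e$ from a lower one. So truthful reporting
is optimal for her, and it gives
\[
V(t,\nu)=(1-r)t+e+K(p-t)^++r(t-p)^+ .
\]
This is continuous in $\nu$.

Fix $h\in I$. Define the \emph{weighted payoff} of player 1 as $1-\theta$ times the
payoff of $\underline s$ plus $\theta$ times the payoff of $h$, interpolating between
adjacent types if $h\notin S$. Against a report $t\ge p$ it equals $rp-e$. Against a
lower report it is at least $\lambda[\theta x_1+\theta(h-x_1)]-e=rh-e$. These bounds
hold for every $\nu$.

Consider the mechanism that Lemma \ref{elicit} provides for $\iota<(r-\beta)e/\beta$.
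Suppose that no equilibrium has a history at which it is offered by player 1 and
rejected with positive probability. Let all types of player 1 send the same message,
make this offer as the proposer, and reject as the responder. The belief about player
2 is a martingale, and $R_p(h)$ is linear in it. So in every equilibrium his weighted
payoff is at least
\[
\beta\big[rR_p(h)-e-\iota\big]+(1-r)\big[\beta R_p(h)-e\big]
=\beta R_p(h)-e+\big[(r-\beta)e-\beta\iota\big].
\]
The last bracket is positive, which contradicts the definition of $e$.

Hence, for each small $\iota$, the offer is rejected with positive probability at some
history. The rejection leads to a triple in $\E(\delta_n)$ with $\delta_nu_2(t)\ge
V(t,\nu)-\iota$ on $\supp\mu$. Let $\iota\to0$ along a convergent subsequence and
divide by $\delta_n$. We obtain a triple in $\E(\delta_n)$ such that
\begin{equation}\label{block}
u_2(t)\ge(1-\beta)t+e'+K(p-t)^++\beta(t-p)^+\qquad\text{for all }t\in\supp\mu,
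\end{equation}
with $e'=E_n(\theta)/\delta_n$. This triple, together with a minimizer $z$ in
\eqref{K}, is the \emph{$n$th configuration} for $\theta$.

A limit point of these configurations as $n\to\infty$ is called \emph{critical} for
$\theta$. Its triple lies in $\E$. It satisfies \eqref{block} with $e'=E(\theta)$, and
its $z$ and $K$ solve \eqref{K} with $r=\beta$.

\subsection*{Step 3: the point $z$ is nearly a worst case}

We show that $\Delta_\beta(z,p)\to\varepsilon$ along any sequence of critical
configurations with $\theta\downarrow\beta$. Put $\eta=\theta-\beta$, so that
$1-\lambda=\eta/\theta$. By compactness we may assume that the configurations converge.
We mark limits with a star; the limit triple lies in $\E$. For a triple in $\E$ and
$s\in I$, define
\[
g(s)=u_1(s)-m(s)+\frac{\varepsilon+(1-\beta)b}{\beta}
=\frac{\varepsilon-\max_{p'}\Delta_\beta(s,p')}{\beta}\ge0 .
\]
If $g(s)=0$ and some optimal price for $s$ is at most $p$, then that price is $p$ and
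$\Delta_\beta(s,p)=\varepsilon$. This follows from the choice of $p$.

By \eqref{K} and \eqref{Ksmall}, both $K$ and $D_1(z)$ are $O(\eta)$. Hence $z^*$ is a
$\beta$-cutoff of $\nu^*$. Let $h\ge z^*$ be the largest $\beta$-cutoff of $\nu^*$. It
is a type in the support of $(\nu^*)^\beta$. Let $\hat p$ be its lowest optimal price
under $\mu^*$. Apply \eqref{W2} at $h$ to the limit triple. The limit of \eqref{block}
and the monotonicity of $u_1^*$ give
\begin{gather*}
\omega\cdot u_2^*\ge(1-\beta)m^*(h)+\varepsilon+\beta\omega(\hat p)(\hat p-p)^+,\\
\nu^*\cdot u_1^*\ge(1-\beta)b^*+(\nu^*)^\beta\cdot u_1^*
=(\nu^*)^\beta\cdot(m^*+g^*)-\varepsilon .
\end{gather*}
The right side of \eqref{W2} is at most $(\nu^*)^\beta\cdot m^*+(1-\beta)m^*(h)$.
Therefore $g^*(h)=0$ and $\hat p\le p$. So $p$ is optimal for $h$ and
$\Delta^*_\beta(h,p)=\varepsilon$. If $z^*=h$, we are done.

Suppose that $z^*<h$. By Fact \ref{prices}, all prices above $p$ are strictly worse
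than $p$ for $z^*$ under $\mu^*$. The same holds for $z$ under $\mu$ when $\eta$ is
small. It thus suffices to show that $g^*(z^*)=0$.

Put $\chi=(p-m(z))/(p-z)\in[0,1]$, and let $\sigma$ be the right slope of $u_1$ at $z$.
Apply \eqref{W2} at $z$. Its weights $\omega$ are supported on $t\le p$, so
\eqref{block} and \eqref{K} give
\[
\omega\cdot u_2\ge(1-\beta)m(z)+E(\theta)+\chi\big[\lambda D_1(z)+(1-\lambda)D_2(z)\big].
\]
For an upper bound, use the decomposition of Step 1 at level $\sigma$. For $s>z$ we
have $m(s)-u_1(s)\le m(z)+g(z)-u_1(z)$ and $u_1(z)=\bar u(s)+\bar Q(s)(z-s)$. For $s\le
z$ we have $u_1(s)+Q(s)(z-s)\ge\bar u(s)+\bar Q(s)(z-s)$. Moreover, $A_v(z-x_v)\ge
\theta(z-x_v)-D_1(z)$ and $\int_0^\sigma(z-x_v)\,dv=u_1(z)-b$. By \eqref{W2} and
\eqref{layers},
\[
\omega\cdot u_2\le m(z)+Ng(z)-b-\theta\big(u_1(z)-b\big)+\sigma D_1(z).
\]
Now combine the two bounds, using $\beta m(z)-b-\beta(u_1(z)-b)=\varepsilon-\beta g(z)$
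and
\[
E(\theta)\ge\Delta^*_\theta(h,p)=\varepsilon-\eta\big(u_1^*(h)-b^*\big).
\]
The result is
\begin{multline}\label{loc}
(\theta-N)g(z)+\chi(1-\lambda)D_2(z)+(\chi\lambda-\sigma)D_1(z)\\
\le\eta\big[u_1^*(h)-b^*-u_1(z)+b+g(z)\big].
\end{multline}

We divide \eqref{loc} by $\eta$ and take limits term by term. Since $g^*(h)=0$, the
bracket on the right converges to $m^*(h)-m^*(z^*)$. Put $F^*=\mu^*(t<p)$. Then
$m^*(h)=p-F^*(p-h)$, and $m^*(z^*)\ge R^*_p(z^*)$ implies $\chi^*\le F^*$. Hence
\[
m^*(h)-m^*(z^*)\le\chi^*(h-z^*).
\]
On the left, $D_2^*(z^*)\ge\beta(h-z^*)$, so the second term has a limit of at least
$\chi^*(h-z^*)$. By convexity of $u_1$,
\[
\limsup\sigma\le\frac{u_1^*(h)-u_1^*(z^*)}{h-z^*}\le\frac{m^*(h)-m^*(z^*)}{h-z^*}\le\chi^* .
\]
As $\lambda\to1$ and $D_1(z)=O(\eta)$, the third term has a nonnegative lower limit.
It follows that $\limsup(\theta-N)g(z)/\eta\le0$. But \eqref{C} gives
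$\liminf(\theta-N)/\eta\ge\gamma(h-z^*)>0$. Therefore $g^*(z^*)=0$, as required.

\subsection*{Step 4: an exact bound}

Let $d_T$ be the smallest distance between two points of $T$, with $d_T=1$ if $T$ is a
singleton. Put $\kappa=\xi/2$ and $\xi'=\kappa\gamma d_T$, and choose $\zeta>0$ with
$2\zeta<\beta\xi'$.

Fix $\theta>\beta$ so close to $\beta$ that $E(\theta)>0$ and every critical
configuration has $\Delta_\beta(z,p)>\varepsilon-\zeta$. This is possible by Step 3.
Pass to a subsequence along which the $n$th configurations converge. Both the limit and
the $n$th configuration, for large $n$, satisfy
\begin{gather*}
\Delta_\beta(z,p)>\varepsilon-\zeta,\qquad
\Delta_\beta(s,p')<\varepsilon+\zeta\quad\text{for all }s,p',\\
\Delta_\beta(z,p')<\varepsilon-\xi+\zeta\quad\text{for all }p'<p .
\end{gather*}
The rest of this step applies to any such configuration. Subtracting these inequalities
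gives $R_p(z)-R_{p'}(z)\ge\kappa$ for all $p'<p$, and
\begin{equation}\label{near}
m(s)-u_1(s)<R_p(z)-u_1(z)+\xi'\qquad\text{for all }s\in I .
\end{equation}

In particular $R_p(s)\ge R_p(z)\ge\underline t$ for $s\ge z$. Hence any price $p'$ with
$R_{p'}(s)\ge R_p(s)$ has $\mu(t\ge p')\ge\gamma$. This has two consequences. First,
$p\in\supp\mu$. Otherwise the next price in the support would beat $p$ at $z$ by at least
$\gamma d_T\ge\xi'$, contrary to \eqref{near} at $s=z$. Thus Lemma \ref{weights} applies to
$(z,p,\kappa)$. Second,
\[
m_\kappa(s)\le\max\{R_p(s),\,m(s)-\xi'\}\qquad\text{for }s\ge z .
\]
By \eqref{near}, this gives $m_\kappa(z)=R_p(z)$.

Let $F=\mu(t<p)$ be the slope of $R_p$, and use the decomposition of Step 1 at level $F$.
We claim that $s'$ can be chosen so that each bracket on the right of \eqref{W1} is at most
\[
R_p(z)-\big[\bar u(s)+\bar Q(s)(z-s)\big].
\]
If $s\le z$ or $Q(s)\le F$, take $s'=z$. Otherwise take $s'=s$. In this case the claimed
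bound equals $R_p(s)-\bar u(s)$. It is at least $R_p(s)-u_1(s)$. Since $\bar u(s)\le
u_1(z)+F(s-z)$, it is also at least $R_p(z)-u_1(z)$, which exceeds $m(s)-\xi'-u_1(s)$ by
\eqref{near}. This proves the claim.

By \eqref{block} and the identity $p-R_p(z)=F(p-z)$, the left side of \eqref{W1} is at least
$(1-\beta)R_p(z)+e'+KF(p-z)$. So \eqref{K} and \eqref{layers} give
\[
e'+F\big[\lambda D_1(z)+(1-\lambda)D_2(z)\big]\le\beta R_p(z)-b+\int_0^FA_v(x_v-z)\,dv .
\]
Put $v_0=\beta F/\theta$, and let $h$ be any maximizer of $v_0x-u_1(x)$ over $x\in S$. Then
$u_1(h)=b+\int_0^{v_0}(h-x_v)\,dv$, and so
\[
\Delta_\theta(h,p)=\beta R_p(z)-b+\theta\int_0^{v_0}(x_v-z)\,dv .
\]
We conclude that
\begin{align}
e'+F\big[\lambda D_1(z)&+(1-\lambda)D_2(z)\big]\notag\\
&\le\Delta_\theta(h,p)+\int_0^{v_0}(A_v-\theta)(x_v-z)\,dv+\int_{v_0}^FA_v(x_v-z)\,dv\notag\\
&\le\Delta_\theta(h,p)+F\Big[\frac\beta\theta D_1(z)+\Big(1-\frac\beta\theta\Big)D_2(z)\Big].
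\label{exact}
\end{align}

\subsection*{Step 5: a kink}

In the $n$th configuration, $e'=E_n(\theta)/\delta_n$, $\Delta_\theta(h,p)\le E_n(\theta)$,
and $\lambda-\beta/\theta=(1-\delta_n)(1-\beta)/\theta$. So \eqref{exact} gives
\[
\frac{1-\delta_n}{\delta_n}E_n(\theta)\le\frac{(1-\delta_n)(1-\beta)}{\theta}\,F\,
\big[D_2(z)-D_1(z)\big].
\]
Hence $FD_2(z)\ge\theta E_n(\theta)$. The limit configuration therefore has $F>0$ and
$D_2(z)>0$. By \eqref{C}, it also has $N<\theta$.

In the limit configuration, $e'=E(\theta)\ge\Delta_\theta(h,p)$ and $\lambda=\beta/\theta$.
Thus \eqref{exact} holds with equality throughout. This has three implications.
\begin{enumerate}
\item $\Delta_\theta(h,p)=E(\theta)$ for every maximizer $h$ of $v_0x-u_1(x)$.
\item For almost all $v<v_0$, we have $(A_v-\theta)(x_v-z)=D_1(z)\ge0$. This forces $x_v\le
z$, since $x_v>z$ would imply $A_v\le N<\theta$.
\item For almost all $v\in(v_0,F)$, we have $A_v(x_v-z)=D_2(z)>0$, and so $x_v>z$.
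\end{enumerate}
Note that $0<v_0<F$. Let $h^-$ and $h^+$ be the left and right limits of the monotone step
function $x_v$ at $v_0$. Then $h^-\le z<h^+$, and both points maximize $v_0x-u_1(x)$. Hence
$u_1(h^+)-u_1(h^-)=v_0(h^+-h^-)>0$.

The two affine functions $\theta'\mapsto\Delta_{\theta'}(h^\pm,p)$ lie below $E$ and touch it
at $\theta$. Their slopes $b-u_1(h^\pm)$ differ. So $E$ is not differentiable at $\theta$. As
$\theta$ was any point sufficiently close to $\beta$ from above, this contradicts the convexity
of $E$. \qed

\section{Proof of Proposition \ref{main}}\label{pf-main}

The triple $(\nu,\mu,u)$ is feasible. By Lemmas \ref{two} and \ref{one},
\begin{equation}\label{guar}
u_2(t)\ge(1-\beta)t,\qquad(1-\beta)b+\beta u_1(s)\ge\beta m(s)
\end{equation}
for all $t$ and $s$, where $b=u_1(\underline s)$. Let $z$ be the largest $\beta$-cutoff of
$\nu$, which is the lowest type in $\supp\nu^\beta$. Take $\omega$ from \eqref{W2} at $z$. Then
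\begin{equation}\label{chain}
\nu^\beta\cdot m\le(1-\beta)b+\nu^\beta\cdot u_1\le\nu\cdot u_1
\le\nu^\beta\cdot m+(1-\beta)m(z)-\omega\cdot u_2\le\nu^\beta\cdot m .
\end{equation}
So every inequality here is an equality, and so is every inequality used to prove \eqref{W2}.

\medskip\noindent\emph{Part (i).}
Put $c=b/\beta$. By monotonicity and \eqref{guar}, every type gets at least $\beta c$ and at
least $m(s)-(1-\beta)c$. Equality in \eqref{chain} shows that the first bound binds on
$\supp(\nu-\nu^\beta)$ and the second binds on $\supp\nu^\beta$. These two sets cover $S$, so
$u_1(s)=\beta c+(m(s)-c)^+$. It also follows that $m\le c$ on the first set and $m\ge c$ on the
second. The $\beta$-cutoffs are the points between the two sets, so $c$ is the value of $m$ at one
of them. The ex ante payoff is given by \eqref{chain}.

\medskip\noindent\emph{Part (ii).}
Every limit point of the discounted equilibrium allocations is a direct mechanism that generates
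$u$. Equality in \eqref{A2} shows that it burns no money. Equality in \eqref{A3}, with
$s'\ge\underline s>0$, shows that $q_1+q_2=1$ at every type profile. In equilibrium, the discounted
value of $q_1+q_2$ is at most the expected discount factor at agreement, so the latter converges to
one. Since transfers are bounded, undiscounted burning also vanishes.

\medskip\noindent\emph{Part (iii).}
We use the notation of Appendix \ref{pf-weights}, with $\kappa=0$ and $p=p(z)$. We have
$\omega(p)>0$. We also have $\omega(t_1)>0$, because $\omega(t>t_1)\le\mu(t>t_1)<1$. By
\eqref{chain}, $u_2(t)=(1-\beta)t$ at $t_1$ and at $p$. Convexity and \eqref{guar} extend this to
all $t\le p$.

For $p\le t_k<\bar t$ we have $\mu(t>t_k)>0=\omega(t>t_k)$. So equality in \eqref{A2} gives
\begin{equation}\label{inc}
u_2(t_{k+1})-u_2(t_k)=Q_2(t_k)(t_{k+1}-t_k).
\end{equation}
Equality in \eqref{A3} gives $q_2(s,t_k)=1$ when $w_k>s'\mu(t_k)$, and $q_2(s,t_k)=0$ when
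$w_k<s'\mu(t_k)$. The maximizers of $\Gamma(y)-s'y$ form the convex hull of the points $\mu(t\ge
t_k)$ at which \eqref{A1} binds. There are two cases.
\begin{itemize}
\item If $s>z$, then $s'=s$. By Fact \ref{prices}, \eqref{A1} is strict for $t_k<p$. Among the other
prices it binds only at $p(s)$. So $q_2(s,t)=\mathbf 1\{t\ge p(s)\}$.
\item If $s\le z$, then $s'=z$. Now \eqref{A1} binds at $p$ and at no higher price. So $q_2(s,t)=1$
for all $t\ge p$.
\end{itemize}
Hence $Q_2(t)=1-\beta+\sum_s\nu^\beta(s)\mathbf 1\{t\ge p(s)\}$ for $t\ge p$. Summing \eqref{inc}
gives the stated formula for $u_2$.

Finally, suppose that a feasible profile $u'$ gives every type at least $u$. Then $u'$ satisfies
\eqref{guar}, which together with feasibility is all that we used to derive the formulas for $u_2$
and $\nu\cdot u_1$. So $u_2'=u_2$ and $\nu\cdot u_1'=\nu\cdot u_1$. Since $\nu$ has full support,
$u'=u$. \qed

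\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Ausubel, L., Cramton, P., and Deneckere, R. (2002). Bargaining with incomplete information. In
\emph{Handbook of Game Theory}, vol.~3, 1897--1945.
\item Cramton, P., Gibbons, R., and Klemperer, P. (1987). Dissolving a partnership efficiently.
\emph{Econometrica} 55, 615--632.
\item de Clippel, G., Fanning, J., and Rozen, K. (2022). Bargaining over contingent contracts under
incomplete information. \emph{American Economic Review} 112, 1522--1554.
\item Fudenberg, D., Levine, D., and Tirole, J. (1985). Infinite-horizon models of bargaining with
one-sided incomplete information. In \emph{Game-Theoretic Models of Bargaining}, 73--98.
\item Gul, F., Sonnenschein, H., and Wilson, R. (1986). Foundations of dynamic monopoly and the Coase
conjecture. \emph{Journal of Economic Theory} 39, 155--190.
\item Inderst, R. (2003). Alternating-offer bargaining over menus under incomplete information.
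\emph{Economic Theory} 22, 419--429.
\item Lu, J., Lu, Z., and Riis, C. (2021). Perfect bidder collusion through bribe and request.
\emph{Games and Economic Behavior} 129, 1--14.
\item Maskin, E., and Tirole, J. (1990). The principal-agent relationship with an informed principal:
the case of private values. \emph{Econometrica} 58, 379--409.
\item McAfee, R.~P. (1992). Amicable divorce: dissolving a partnership with simple mechanisms.
\emph{Journal of Economic Theory} 56, 266--293.
\item Myerson, R. (1981). Optimal auction design. \emph{Mathematics of Operations Research} 6, 58--73.
\item Myerson, R. (1983). Mechanism design by an informed principal. \emph{Econometrica} 51, 1767--1797.
\item Myerson, R. (1984). Two-person bargaining problems with incomplete information.
\emph{Econometrica} 52, 461--487.
\item Mylovanov, T., and Tr\"oger, T. (2014). Mechanism design by an informed principal: private values
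with transferable utility. \emph{Review of Economic Studies} 81, 1668--1707.
\item Okada, A. (2016). A non-cooperative bargaining theory with incomplete information: verifiable
types. \emph{Journal of Economic Theory} 163, 318--341.
\item \Peski, M. (2022). Bargaining with mechanisms. \emph{American Economic Review} 112, 2044--2082.
\item \Peski, M. (2024). Bargaining with mechanisms: two-sided incomplete information. Working paper,
University of Toronto.
\item \Peski, M. (2026). Mechanism design with a status quo game. arXiv:2612.36886.
\item Rubinstein, A. (1982). Perfect equilibrium in a bargaining model. \emph{Econometrica} 50, 97--109.
\item Shaked, A., and Sutton, J. (1984). Involuntary unemployment as a perfect equilibrium in a
bargaining model. \emph{Econometrica} 52, 1351--1364.
\end{list}

\end{document}
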